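\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\Per}{\operatorname{Per}}

\title[Illposedness for mass-critical periodic NLS]{Illposedness for the mass-critical nonlinear Schr\"odinger equation on $\T^d$, $d\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d\geq3$, we prove that the equation $(i\partial_t+\Delta)u=\pm|u|^{4/d}u$ is illposed in the critical space $L^2(\T^d)$ in the sense of Hadamard. Each datum in a dense set has two solutions that separate immediately, and both are strong limits of solutions with smooth data. In the focusing case we work with small data. In particular, the known range $p>\frac43$ for critical local wellposedness on $\T^3$ cannot be extended to its endpoint.
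\end{abstract}

\maketitle

\section{Introduction}

We study the nonlinear Schr\"odinger equation (NLS) on $\T^d=(\R/2\pi\Z)^d$ with data at the scaling regularity:
\begin{equation}\label{NLS}
\begin{cases}
(i\partial_t+\Delta)u=\mu|u|^pu, & \mu=\pm1,\\
u(0)\in H^{s_c}(\T^d), & s_c=\frac d2-\frac2p.
\end{cases}
\end{equation}
The equation is \emph{defocusing} if $\mu=1$ and \emph{focusing} if $\mu=-1$. On $\T^3$, Lee \cite{Lee} proved local wellposedness for $p\geq2$ and stated the conjecture that it holds for all $p>\frac43$. Kwak and Kwon \cite{KK} proved this conjecture. We consider the endpoint $p=\frac4d$, $s_c=0$, which is the \emph{mass-critical} problem.

Put $\varepsilon_0=\infty$ in the defocusing case, and let $\varepsilon_0>0$ be a small dimensional constant in the focusing case. Smooth data with $L^2$ norm at most $3\varepsilon_0$ then have unique solutions in $L^\infty([0,1];H^1)$; see Lemma \ref{lem:wp}. Our main result is the following.

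\begin{theorem}[Illposedness]\label{thm:main}
Fix $d\geq3$, $p=\frac4d$ and $\mu=\pm1$. For every $f$ in a dense subset of $\{f\in L^2(\T^d):\|f\|_2<\varepsilon_0\}$, there are two sequences of smooth data converging to $f$ in $L^2$ with the following properties.
\begin{enumerate}
\item The corresponding solutions converge in
\[
C([0,1];L^2(\T^d))\cap L^r([0,1]\times\T^d)\quad\text{for every }r<2+\tfrac4d.
\]
The limits $u,\tilde u$ are mass-conserving distributional solutions of \eqref{NLS} with $u(0)=\tilde u(0)=f$.
\item There is no $T>0$ such that $u=\tilde u$ on $[0,T]$.
\end{enumerate}
Consequently, for any $T>0$, the data-to-solution map has no continuous extension to any nonempty open subset of this ball, even as a map into $\mathcal D'((0,T)\times\T^d)$.
\end{theorem}

Together with \cite{KK}, this shows that for $3\leq d\leq7$ and $p\geq\frac4d$, problem \eqref{NLS} is locally wellposed if and only if $p>\frac4d$. We also treat rectangular tori, by replacing $\Delta$ with $\Delta_{\mathbf b}=\sum b_i^2\partial_i^2$.

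\begin{theorem}\label{thm:rect}
Theorem \ref{thm:main} holds for $\Delta_{\mathbf b}$, with $\varepsilon_0$ depending on $\mathbf b$, for every rational $\mathbf b\in(0,\infty)^d$ and for a residual set of $\mathbf b\in(0,\infty)^d$.
\end{theorem}

The closest earlier results are these.
\begin{enumerate}
\item The critical theory for $s_c>0$ rests on the Strichartz estimates of \cite{Bo,BD,KV}. It was developed for algebraic nonlinearities in \cite{HTT,KV}, among other works, and for non-algebraic ones in \cite{Lee,KK}. The result of \cite{KK} covers $0<s_c<1+p$ in every dimension.
\item Bourgain \cite{Bo} observed that the $L^{2+4/d}$ Strichartz estimate must lose a logarithm. The sharp loss was found by Herr and Kwak \cite{HK1} for $d=2$, by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} for $d=1$, and by Wei \cite{Wei} in all dimensions. Wei's theorem, which is a recent preprint, is an input to our proof.
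\item For $d=1,2$, Kishimoto \cite{Ki} showed that the mass-critical flow is not smooth on $L^2$. Herr and Kwak \cite{HK2} showed that it is not uniformly continuous for $d=2$; the analogue for $d=1$ is stated in \cite{DFGGL}. These results exclude a contraction argument, but they leave open the existence of a continuous flow.
\item Below $L^2$, nonuniqueness of generalized solutions and discontinuity of the flow are known for the cubic equation on $\T$ \cite{Ch,Mo}.
\end{enumerate}
From \cite{HK2} we take the idea that a periodized Gaussian rotates in phase at a logarithmically large rate. The use of dilated frequency sets to isolate resonances is as in \cite{CKSTT}. The picture of an error travelling from infinitely fine scales to coarse ones in finite time is due to Lorenz \cite{Lo}. For a different multiscale proof of nonuniqueness from critical data, for the Navier--Stokes equations, see \cite{CP}.

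The paper is organized as follows. Section \ref{sec:prelim} collects notation and tools, and Section \ref{sec:main} contains the construction. The datum is a sum of infinitely many \emph{levels} at widely separated frequencies. Each level is built from many Galilean copies of a periodized Gaussian. The logarithmic phase rotation turns it into a pendulum, whose frequency we may prescribe however small its mass is. Different levels behave like independent random variables. They nevertheless interact, because the average of a non-polynomial nonlinearity depends on the whole distribution of each level. In one solution every pendulum climbs to its unstable equilibrium. In the other, one very high pendulum hangs down. This topples the pendulum below it, and the process reaches every level.

We close with the limitations of the method. The interaction just described is an eighth-order term in the Taylor expansion of $|u|^{2+4/d}$. It vanishes for $d=1,2$, so our argument does not cover those dimensions. We also do not treat every irrational torus.

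\section{Notation and preliminary results}\label{sec:prelim}

From now on $d\geq3$ and
\[
p=\tfrac4d,\qquad q=p+2\in(2,4),\qquad p_1=\min(p,1),\qquad F(z)=|z|^pz.
\]
Tori carry normalized Haar measure, and functions on them are also regarded as random variables. Time ranges over $[0,1]$ unless stated otherwise. We write $\jp z=1+|z|$, and $P_N,P_{\leq N}$ are Littlewood--Paley projections. We use the inequality
\begin{equation}\label{elem}
\big||z+w|^p-|z|^p\big|\lesssim|w|^{p_1}(|z|+|w|)^{p-p_1}
\end{equation}
and two consequences of the embedding $H^{d/(d+2)}\subset L^q$:
\begin{equation}\label{sob}
\|P_{>N}f\|_q\lesssim N^{-2/(d+2)}\|f\|_{H^1},\qquad \|f\|_q^q\lesssim\|f\|_2^p\|f\|_{H^1}^2.
\end{equation}

\begin{theorem}[Strichartz estimate; {\cite[Theorem 1.2]{Wei}}]\label{thm:str}
Let $\ell\geq1$ and $N\geq2$. If $\hat f$ is supported in a cube of side $N$ in $\Z^\ell$, then
\[
\int_{\T^{1+\ell}}|e^{it\Delta}f|^{2+4/\ell}\lesssim_\ell(\log N)\,\|f\|_2^{2+4/\ell}.
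\]
\end{theorem}

The sharp logarithm is needed only in Section \ref{sec:pend}. Elsewhere the loss $N^\epsilon$ of \cite{BD} suffices. The next lemma uses the cube decomposition of \cite{HTT,KV,Lee}.

\begin{lemma}[Weighted estimate]\label{lem:weight}
Let $\lambda\geq1$ be an integer, $\|f\|_{L^\infty_tH^1}\leq A$, and $V(t,x)=|f(t,\lambda x)|^p$. Then, uniformly in $\lambda$,
\[
\|V^{1/2}e^{it\Delta}g\|_{L^q_tL^2_x([0,2\pi]\times\T^d)}\lesssim_A\|g\|_2.
\]
The same holds if $V$ is first averaged over some coordinates of $x$.
\end{lemma}

\begin{proof}
By \eqref{elem} and \eqref{sob}, translation acts H\"older continuously on $|f(t)|^p$ in $L^{q/p}$. Hence $\|P_N|f(t)|^p\|_{q/p}\lesssim_AN^{-c}$ for some $c>0$, and averaging preserves this bound. Partition each coset of $\lambda\Z^d$ into translates $Q$ of $\lambda\{1,\dots,N\}^d$. Multiplication by $(P_N|f|^p)(t,\lambda x)$ connects each $Q$ to $O(1)$ others. Thus, for $u=e^{it\Delta}g$,
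\[
\Big\|\int V|u|^2dx\Big\|_{L_t^{q/2}}\lesssim_A\sum_NN^{-c}\sum_Q\|P_Qu\|_{L^q_{t,x}}^2.
\]
Galilean invariance, scaling and Theorem \ref{thm:str} give $\|P_Qu\|_q\lesssim N^{c/4}\|P_Qg\|_2$, so the sum converges.
\end{proof}

Higher levels will act on lower ones by averaging the nonlinearity.

\begin{definition}
A \emph{background} is a family $Z(t)\in L^q$ of complex random variables with rotation-invariant laws, continuous in $t$ with values in $L^2$. We put $F_Z(z)=\E F(z+Z(t))$. Sums of backgrounds are independent sums. For a function $v(t,x)$, we write $v^\circ$ for the background $e^{i\alpha}v(t,x)$, where $(\alpha,x)\in\T^{1+d}$.
\end{definition}

\begin{lemma}\label{lem:bg}
Suppose $\|Z(t)\|_2,\|\tilde Z(t)\|_2\leq A$. Then $F_Z(z)$ is $z$ times a real function of $|z|$. With constants depending on $A$, the function $F_Z-F$ is globally Lipschitz, and
\begin{align}
|F_Z(z)-F_Z(w)|&\lesssim(1+|z|^p+|w|^p)|z-w|,\label{bg1}\\
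|F_Z(z)-F_{\tilde Z}(z)|&\lesssim\jp z^p\|Z-\tilde Z\|_2.\label{bg2}
\end{align}
\end{lemma}

\begin{proof}
We have $F_Z(z)=\E\,\Gamma(z,|Z|)$, where $\Gamma(z,r)=\int_\T F(z+re^{i\alpha})d\alpha$. The function $\Gamma$ commutes with rotations and reflections of $z$. It is $C^1$, homogeneous of degree $1+p$, even in $r$, and smooth where $|r|\neq|z|$. Expand in $r$ when $r<|z|/2$, and in $z$ when $r>2|z|$. Since $p<2$, this gives
\[
|D_z\Gamma(z,r)-DF(z)|\lesssim r^p,\qquad|\partial_r\Gamma(z,r)|\lesssim|z|(|z|+r)^{p-1}\lesssim\jp z^p\jp r.
\]
Now take expectations.
\end{proof}

We record the law of a complex random variable $V$ through
\[
\vp_V(\rho)=\E J_0(2\rho|V|),\qquad\rho\geq0,
\]
where $J_0$ is the Bessel function. This is the angular average of the characteristic function. Hence $|\vp_V|\leq1$ and $|\vp_V-\vp_{V'}|\leq2\rho\|V-V'\|_2$. Also $\vp_{V+V'}=\vp_V\vp_{V'}$ if $V'$ is rotation invariant and independent of $V$. Since $2<q<4$ and $J_0(2\rho)\geq1-\rho^2$, scaling gives a constant $c_q>0$ such that
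\begin{equation}\label{moment}
\E|V|^q=c_q\int_0^\infty\big(\vp_V(\rho)-1+\rho^2\E|V|^2\big)\rho^{-1-q}d\rho.
\end{equation}

Finally we describe the periodized Gaussian. For large $n$ and $(s,y,y')\in\T\times\T\times\T^{d-1}$, put
\[
\vartheta(s,y)=c_n\sum_{k\in\Z}e^{-k^2/2n^2}e^{i(ky-k^2s)},\quad
\vartheta'(s,y')=\prod_{i=1}^{d-1}\vartheta(s,y_i'),\quad\Theta=\vartheta\vartheta',
\]
where $c_n>0$ is chosen so that $\|\vartheta(s)\|_2=1$. Let $\Lambda(s)=\|\vartheta(s)\|_\infty$.

\begin{lemma}[Logarithmic phase rotation]\label{lem:theta}
There are real numbers $L_n\sim\log n$ such that
\begin{equation}\label{theta1}
\Big\|\int_\T e^{-is\Delta}F(\Theta(s))\,ds-L_n\Theta(0)\Big\|_2\lesssim1.
\end{equation}
Moreover $|\{\Lambda>\alpha\}|\lesssim\alpha^{-4}$. For $r_1,r_2\geq0$,
\begin{equation}\label{theta2}
\int_{\T^{1+d}}|\vartheta|^{r_1}|\vartheta'|^{r_2}\lesssim1\quad\text{if }(r_1-2)_++(d-1)(r_2-2)_+<4.
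\end{equation}
\end{lemma}

\begin{proof}
Let $g(x)=e^{-|x|^2/2}$ on $\R^d$. The lens transform (see \cite{Tao}) gives
\begin{equation}\label{lens}
\int_\R e^{-it\Delta}F(e^{it\Delta}g)\,dt=\int_{-\pi/4}^{\pi/4}e^{i\alpha(-\Delta+|x|^2-d)}F(g)\,d\alpha=c\,g,\qquad c>0.
\end{equation}
Indeed, on even functions the spectrum of $-\Delta+|x|^2-d$ lies in $4\Z$, so the integral is a multiple of the projection onto $g$. This is the known Euler--Lagrange identity for Gaussians \cite{CQ}.

By Poisson summation, $\Theta(t)$ is the periodization $\Per E(t)$ of
\[
E(t,x)=A_nn^{d/2}(e^{in^2t\Delta}g)(nx),\qquad A_n\sim1.
\]
We have $|E|=A_nw^{-d/2}e^{-|x|^2/2w^2}$, where $w=n^{-1}(1+4n^4t^2)^{1/2}$. Take the Farey dissection of order $n$ and write $s=2\pi b/r+t$, with $r\leq n$. The arc of $b/r$ contains $\{|t|\leq\pi/(rn)\}$ and lies in $\{|t|\leq2\pi/(rn)\}$. On it $rw\lesssim1$, and
\[
\Theta(s,x)=\sum_{l\in\Z^d}G_l\,E(t,x-2\pi l/r).
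\]
Here the normalized Gauss sums $G_l$ have modulus $0$ or $\kappa_r=(\gcd(r,2)/r)^{d/2}$.

The term centered nearest to $x$ is $O((rw)^{-d/2})$. The other terms sum absolutely to $O_K((rw)^K)$ for every $K$. Therefore
\[
F(\Theta(s))=\kappa_r^p\,e^{2\pi i(b/r)\Delta}\Per F(E(t))+O_{L^\infty}(1).
\]
The Fourier transform of the Gaussian $F(E(t))$ is
$O(n^{2-d/2}\jp{n^2t}^{-2}e^{-c|\xi|^2/n^2})$. So $\|\Per F(E(t))\|_2\lesssim n^2\jp{n^2t}^{-2}$, and extending the $t$ integral from the arc to $\R$ costs $O(\kappa_r^pr/n)$. As $\kappa_r^p\sim r^{-2}$, these errors sum to $O(1)$. Now \eqref{lens} gives \eqref{theta1} with $L_n\sim\sum_{b/r}r^{-2}\sim\log n$.

We have also shown that $\Lambda(s)\lesssim(rw)^{-1/2}$. Thus $\Lambda(s)>\alpha$ forces $r\lesssim n\alpha^{-2}$ and $|t|\lesssim(rn\alpha^2)^{-1}$. These conditions define a set of measure $O(\alpha^{-4})$. Finally, \eqref{theta2} follows from $\int|\vartheta(s,y)|^{r_1}dy\leq\Lambda(s)^{(r_1-2)_+}$.
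\end{proof}

\section{The instability estimate}\label{sec:main}

This section proves the following statement.

\begin{proposition}\label{prop:main}
Let $\|f\|_2<\varepsilon_0$ and $\varepsilon>0$. There are positive numbers $c_j$ and $T_j\to0$, and solutions $u^M,\tilde u^M$ of \eqref{NLS} with smooth data, such that:
\begin{enumerate}
\item $\|u^M(0)-f\|_2\leq\varepsilon$, and $\|u^M(0)-\tilde u^M(0)\|_2\to0$ as $M\to\infty$;
\item both sequences are precompact in $C_tL^2_x\cap L^r_{t,x}$ for every $r<q$;
\item $\sup_{t\leq T_j}\|u^M(t)-\tilde u^M(t)\|_2\geq c_j$ whenever $M>j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:main}]
Pass to a subsequence along which both sequences converge in all these spaces. The limits conserve mass. They solve \eqref{NLS} because $1+p<q$. By (1), they have the same datum, which is within $\varepsilon$ of $f$. By (3), they differ on every interval $[0,T_j]$.
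\end{proof}

We prove Proposition \ref{prop:main} in four steps. We first average over the oscillations of a single level, and then reduce that level to a pendulum. Next we assemble the levels and compute their interaction. Lastly we propagate the instability.

\subsection{Averaging over one level}

Fix $m\geq1$ and put $m'=m^{d-1}$. Take disjoint index sets with $|I_1|=|I_2|=m$, $|I_1'|=|I_2'|=m'$ and $|I_0|=20$. The \emph{rows} are the elements of $I_0\cup I_1\cup I_2$, and the \emph{columns} are the elements of $I_0\cup I_1'\cup I_2'$. Put
\[
\mathcal W=\big((I_1\cup I_2)\times(I_1'\cup I_2')\big)\cup\{(\nu,\nu):\nu\in I_0\}.
\]
Let $\Omega$ be the torus with one coordinate $s$, coordinates $(\phi_\nu,y_\nu)\in\T^2$ for each row, and coordinates $(\phi'_{\nu'},y'_{\nu'})\in\T\times\T^{d-1}$ for each column. Let $\cH^\sigma$ be the space of functions
\begin{equation}\label{cell}
U=\sum_{(\nu,\nu')\in\mathcal W}e^{i(\phi_\nu+\phi'_{\nu'})}(e^{is\Delta}f_{\nu\nu'})(y_\nu,y'_{\nu'}),\qquad\|U\|_{\cH^\sigma}^2=\sum\|f_{\nu\nu'}\|_{H^\sigma}^2.
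\end{equation}
We call the $f_{\nu\nu'}$ \emph{profiles}. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto $\cH^0$.

Given a background $Z$, we will compare
\begin{equation}\label{NLSZ}
(i\partial_t+\Delta)u=\mu F_Z(u)
\end{equation}
with the averaged system
\begin{equation}\label{sys}
\begin{aligned}
(i\partial_t+\Delta)v&=\mu\int_\Omega F_Z(v+U)=\mu F_{Z+U}(v),\\
i\partial_tU&=\mu\,\Pi\int_{\T^d}F_Z(v+U)\,dx=\mu\,\Pi F_{Z+v^\circ}(U).
\end{aligned}
\end{equation}
The last equality holds because shifting every $\phi_\nu$ by $\alpha$ multiplies elements of $\cH^0$ by $e^{i\alpha}$. The case $U=0$ of \eqref{sys} is \eqref{NLSZ}.

\begin{lemma}\label{lem:wp}
Let $(v_0,U_0)\in H^1\times\cH^1$ and $\|v_0\|_2\leq3\varepsilon_0$. Then \eqref{sys} has a unique solution with these data that is bounded in $H^1\times\cH^1$ and Lipschitz in $H^{-1}\times\cH^{-1}$. It conserves $\|v\|_2$ and $\|U\|_2$, and
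\[
\|v(t)\|_{H^1}\lesssim\|v_0\|_{H^1},\qquad\|U(t)\|_{\cH^1}\leq\|U_0\|_{\cH^1}.
\]
The constant depends only on bounds for the $L^2$ norms of $v_0,U_0,Z$. For data bounded in $H^1\times\cH^1$, the solution depends continuously in $C_tL^2$ on the data in $L^2$ and on $Z\in C_tL^2$.
\end{lemma}

\begin{proof}
Truncate $v$ and the profiles by a sharp frequency projection $P$. Both masses are conserved. So is $\jp{i\partial_sU,U}=\sum\|\nabla f_{\nu\nu'}\|_2^2$, because $\operatorname{Re}\big(\partial_s\bar U\,F_{Z+v^\circ}(U)\big)$ is an $s$-derivative.

Let $E(v)=\frac12\|v\|_{H^1}^2+\frac\mu q\|v\|_q^q$. By \eqref{sob}, $E(v)\sim\|v\|_{H^1}^2$; this requirement fixes $\varepsilon_0$. The function $B=F_{Z+U}-F$ is Lipschitz and vanishes at $0$, so \eqref{sob} gives
\[
|\dot E|\leq|\jp{\nabla v,\nabla B(v)}|+\|v\|_q^{q-1}\|PB(v)\|_q\lesssim\|v\|_{H^1}^2.
\]
Gronwall's inequality and compactness give a solution with the stated bounds.

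For two solutions put $w=v-\tilde v$, $W=U-\tilde U$ and $V=1+|v|^p+|\tilde v|^p$. Use Lemmas \ref{lem:weight} and \ref{lem:bg}, duality, and the Christ--Kiselev lemma \cite{CK}. On an interval $I$ starting at $t_0$ they give
\begin{multline*}
\|w\|_{L^\infty L^2}+\|V^{1/2}w\|_{L^qL^2}\\
\lesssim\|w(t_0)\|_2+|I|^{p/q}\big(\|V^{1/2}w\|_{L^qL^2}+\|W\|_{L^\infty L^2}+\|Z-\tilde Z\|_{L^\infty L^2}\big).
\end{multline*}
Next apply Lemma \ref{lem:weight} to each pair of summands in \eqref{cell}, after integrating the weight over the variables that the two do not share. We obtain $\E(|U|^p+|\tilde U|^p)|W|^2\lesssim\|W\|_2^2$. Hence
\[
\tfrac d{dt}\|W\|_2^2\lesssim\|W\|_2^2+\|w\|_2^2+\|Z-\tilde Z\|_2^2.
\]
Iterating over short intervals proves uniqueness and continuity.
\end{proof}

We now realize $U$ as a function on $\T^d$. Let $\lambda$ be a large integer. Assign a frequency $\xi_\nu\in\Z$ to each row and $\xi'_{\nu'}\in\Z^{d-1}$ to each column, so that all their components are distinct members of the sequence $\lambda^3,\lambda^9,\lambda^{27},\dots$. Write $x=(x_1,x')$, and define $R_tU(x)$ by the substitution
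\begin{equation}\label{subst}
\begin{gathered}
s=\lambda^2t,\qquad\phi_\nu=\xi_\nu x_1-\xi_\nu^2t,\qquad y_\nu=\lambda(x_1-2\xi_\nu t),\\
\phi'_{\nu'}=\xi'_{\nu'}\cdot x'-|\xi'_{\nu'}|^2t,\qquad y'_{\nu'}=\lambda(x'-2\xi'_{\nu'}t).
\end{gathered}
\end{equation}
We write $RU(t)=R_tU(t)$. Galilean invariance gives $(i\partial_t+\Delta)RU=R(i\partial_tU)$.

Let $U^{[t]}$ be the random variable obtained by making this substitution only in $s,y,y'$, with $x$ and all the phases independent and uniform. The map $U\mapsto U^{[t]}$ is an $L^2$ isometry. The law of $U^{[t]}$ is unchanged if the phases are shifted.

\begin{lemma}[Equidistribution]\label{lem:equi}
As $\lambda\to\infty$, uniformly in $t$, $\rho$ and $(v,U)$ in a bounded subset of $H^1\times\cH^1$,
\[
\|v+R_tU\|_2^2=\|v\|_2^2+\|U\|_2^2+o(1),\qquad\vp_{v+R_tU}=\vp_v\vp_{U^{[t]}}+o(1)\jp\rho.
\]
For $2\leq r\leq q$, uniformly for $U$ bounded in $L^\infty_t\cH^1\cap\mathrm{Lip}_t\cH^{-1}$,
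\[
\|RU\|_{L^r_{t,x}}=\|U\|_{L^r([0,1]\times\Omega)}+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{sob}, applied to each summand, we may truncate $v$ and the profiles at a fixed frequency. The integrands then range over compact sets of continuous functions, so Weyl's criterion applies.

For fixed $t$, use the map $x\mapsto(x,\lambda x,(\xi_\nu x_1)_\nu,(\xi'_{\nu'}\cdot x')_{\nu'})$. It pulls each nontrivial character back to a nontrivial character once $\lambda$ is large. For the last claim, \eqref{subst} turns each nontrivial character of $\Omega$ into $e^{i(K\cdot x+\omega t)}$, where either $K\neq0$ for large $\lambda$ or $|\omega|\to\infty$.
\end{proof}

\begin{proposition}[Averaging]\label{prop:avg}
Fix $m$, $A$ and $\kappa\in(0,1)$. Suppose that
\[
\|v_0\|_{H^1}+\|U_0\|_{\cH^1}+\|Z\|_{C^\kappa_tL^2}\leq A,\qquad\|v_0\|_2+\|U_0\|_2\leq2\varepsilon_0.
\]
Let $(v,U)$ solve \eqref{sys} with data $(v_0,U_0)$, and let $u$ solve \eqref{NLSZ} with datum $v_0+R_0U_0$. Then, uniformly as $\lambda\to\infty$,
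\begin{align}
\|u-v-RU\|_{L^\infty_tL^2_x\cap L^q_{t,x}}&\to0,\label{avg1}\\
\|u(t)-e^{it\Delta}u(0)\|_2&\lesssim t^{1/8}.\label{avg2}
\end{align}
\end{proposition}

\begin{proof}
Constants and exponents may depend on $m,A,\kappa$, but not on $\lambda$.

\textbf{Step 1: resonances.} Consider a character of $\T^d\times\Omega$. Denote its frequencies in $x,s,\phi_\nu,y_\nu,\phi'_{\nu'},y'_{\nu'}$ by $k,n_0,n_\nu,l_\nu,n'_{\nu'},l'_{\nu'}$. If it occurs in a function of $v+U$, the phase symmetries of \eqref{cell} force
\begin{equation}\label{select}
\sum_{I_1\cup I_2}n_\nu=\sum_{I_1'\cup I_2'}n'_{\nu'},\qquad n_\nu=n'_\nu\quad(\nu\in I_0).
\end{equation}
Under \eqref{subst} it becomes $e^{i(K\cdot x+\omega t)}$. With $l=\sum l_\nu$ and $l'=\sum l'_{\nu'}$,
\begin{align*}
\omega+|K|^2=n_0\lambda^2&+\Big(k_1+\lambda l+\sum n_\nu\xi_\nu\Big)^2-\sum\big(n_\nu\xi_\nu^2+2\lambda l_\nu\xi_\nu\big)\\
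&+\Big|k'+\lambda l'+\sum n'_{\nu'}\xi'_{\nu'}\Big|^2-\sum\big(n'_{\nu'}|\xi'_{\nu'}|^2+2\lambda l'_{\nu'}\cdot\xi'_{\nu'}\big).
\end{align*}
This is an integer polynomial in $\lambda$. The sums of two of the exponents $0,1,3,9,\dots$ are distinct. So if the polynomial is constant, then
\[
n_\nu^2=n_\nu,\qquad n_\nu n_{\tilde\nu}=0\ \ (\nu\neq\tilde\nu),\qquad l_\nu=n_\nu l,\qquad n_\nu k_1=0.
\]
The same holds for the columns, and $n_0=-l^2-|l'|^2$. By \eqref{select}, the character then either depends only on $x$ or belongs to $\cH^0$. These are the characters retained in \eqref{sys}.

\textbf{Step 2: linear estimates.} Put $w=u-v-RU$ and $G=F_Z(v+U)$. Then $w(0)=0$ and
\begin{gather*}
(i\partial_t+\Delta)w=\mu[F_Z(u)-F_Z(v+RU)]+\mu\mathcal E,\\
\mathcal E=F_Z(v+RU)-\int_\Omega G-R\,\Pi\int_{\T^d}G\,dx.
\end{gather*}
Let $V$ be the sum of $1$, $|v|^p$, and the $p$-th powers of the moduli of the summands of $RU$. For a small $\epsilon>0$ and an interval $I$ starting at $t_0$, define
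\[
\|w\|_*=\|w\|_{L^\infty_IL^2}+\|V^{1/2}w\|_{L^q_IL^2}+\lambda^{-\epsilon}\|w\|_{L^q_IL^q},\qquad\mathcal Df=\int_{t_0}^te^{i(t-t')\Delta}f\,dt'.
\]
Note that $\|w\|_*\lesssim\|w\|_{L^\infty_IL^q}$. Lemma \ref{lem:wp} gives $\|w\|_{L^\infty H^1}\leq\lambda^C$. So for $P=P_{\leq\lambda^{C'}}$ with $C'$ large, \eqref{sob} gives $\|(1-P)w\|_*\leq\lambda^{-1}$. Theorem \ref{thm:str} and Lemma \ref{lem:weight} give $\|Pe^{it\Delta}g\|_*\lesssim\|g\|_2$. By duality and the Christ--Kiselev lemma,
\begin{equation}\label{duh}
\|P\mathcal D(V^{1/2}f_1+f_2)\|_*\lesssim\|f_1\|_{L^{q'}_IL^2}+\lambda^\epsilon\|f_2\|_{L^{q'}_IL^{q'}}.
\end{equation}
The dual of Theorem \ref{thm:str} also gives $\|PR_t\Pi g\|_2\lesssim\lambda^\epsilon\|g\|_{L^{q'}(\Omega)}$.

\textbf{Step 3: the error.} Truncate $v$ and the profiles of $U$ at frequency $N$. By \eqref{sob}, \eqref{bg1} and Step 2, this changes $P\mathcal D\mathcal E$ by $O(\lambda^\epsilon N^{-2/(d+2)})$ in $\|\cdot\|_*$.

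After truncation, $G$ is Lipschitz on $\T^d\times\Omega$ and $C^\kappa$ in time, with norms $O(N^C)$, by Lemma \ref{lem:bg}. Replace it by a Fej\'er mean of order $N^{C_1}$, with uniform error $O(N^{-1})$. By Step 1, what remains of $\mathcal E$ is a sum of $O(N^{C_2})$ terms $g(t)e^{i(K\cdot x+\omega t)}$. In each term $\|g\|_{C^\kappa}\lesssim N^{C_2}$, and $\omega+|K|^2$ is a nonconstant integer polynomial in $\lambda$ with coefficients $O(N^{C_2})$.

Take $N$ to be a small power of $\lambda$. Then $|\omega+|K|^2|\geq\lambda/2$, so the Duhamel integral of each term is $O(N^{C_2}\lambda^{-\kappa})$ uniformly. Hence $\|P\mathcal D\mathcal E\|_*\lesssim\lambda^{-c}$ for all small $\epsilon$, with $c\in(0,1)$ independent of $\epsilon$.

\textbf{Step 4: conclusion.} Since $|F_Z(u)-F_Z(v+RU)|\lesssim V|w|+|w|^{1+p}$, estimate \eqref{duh} gives
\[
\|w\|_*\lesssim\|w(t_0)\|_2+|I|^{p/q}\|w\|_*+\lambda^{q\epsilon}\|w\|_*^{1+p}+\lambda^{-c}.
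\]
Take $q\epsilon<pc$. A continuity argument on $O(1)$ short intervals gives $\|w\|_*\lesssim\lambda^{-c}$, and \eqref{avg1} follows.

In particular $\|u\|_{L^q_{t,x}}\lesssim1$. Also $e^{it\Delta}u(0)=e^{it\Delta}v_0+R_tU_0$ is bounded in $L^\infty_tL^q_x$. By conservation of mass,
\[
\|u(t)-e^{it\Delta}u(0)\|_2^2\leq2\int_0^t|\jp{F_Z(u),e^{it'\Delta}u(0)}|\,dt'\lesssim t^{1/q}.
\]
This implies \eqref{avg2}.
\end{proof}

\subsection{Reduction to a pendulum}\label{sec:pend}

Fix $\tau\geq1$ and $\sigma\in(0,1]$. We take $m=\lceil(L_n/\tau)^{1/2}\rceil$, so that $m^{-2}L_n\to\tau$ as $n\to\infty$. Put $\vartheta_1'=\vartheta'$, $\vartheta_2'=1$ and $\Theta_\beta=\vartheta\vartheta'_\beta$. For $\alpha,\beta\in\{1,2\}$ define
\[
X_\alpha=\frac1{\sqrt m}\sum_{\nu\in I_\alpha}e^{i\phi_\nu}\vartheta(s,y_\nu),\qquad
X'_\beta=\frac1{\sqrt{m'}}\sum_{\nu'\in I'_\beta}e^{i\phi'_{\nu'}}\vartheta'_\beta(s,y'_{\nu'}).
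\]
For a complex $2\times2$ matrix $C=(c_{\alpha\beta})$, put
\[
h^C=X^TCX',\qquad S_\sigma=\sigma\sum_{\nu\in I_0}e^{i(\phi_\nu+\phi_\nu')}.
\]
Then $\|h^C\|_2$ is the Hilbert--Schmidt norm $\|C\|$. The role of $S_\sigma$ is to smooth the nonlinearity. Since $\vp_{S_\sigma}(\rho)=J_0(2\sigma\rho)^{20}=O(\rho^{-10})$, its law has a compactly supported $C^3$ density.

Let $G,G'$ be independent standard Gaussian vectors in $\mathbb C^2$. Conditioning on $G'$, we find
\begin{equation}\label{phiC}
\vp_C(\rho):=\vp_{G^TCG'}(\rho)=\E e^{-\rho^2|CG'|^2}=\big(1+\|C\|^2\rho^2+|\det C|^2\rho^4\big)^{-1}.
\end{equation}

Consider \eqref{sys} with $U_0=h^{C_0}+S_\sigma$. These data are invariant under permutations within each of $I_1,I_2,I_1',I_2'$, and under translations of $y_\nu,y_\nu'$ for $\nu\in I_0$. By uniqueness, $U=h+S$, where $S=\sum_{I_0}\sigma_\nu(t)e^{i(\phi_\nu+\phi'_\nu)}$ and $h$ is \emph{symmetric}, meaning that
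\begin{equation}\label{sym}
h=\frac1{\sqrt{mm'}}\sum_{\alpha,\beta}\ \sum_{\nu\in I_\alpha,\,\nu'\in I'_\beta}e^{i(\phi_\nu+\phi'_{\nu'})}(e^{is\Delta}f_{\alpha\beta})(y_\nu,y'_{\nu'}).
\end{equation}
Each summand of $S$ is independent of the rest of $U$. Thus $i\dot\sigma_\nu=\mu F_{Z'}(\sigma_\nu)$ for some background $Z'$, and so $|\sigma_\nu|=\sigma$. In the same way,
\[
i\partial_th=\mu\Pi F_W(h),\qquad W=v^\circ+S+Z.
\]
We compare $h$ with $h^{C(t)}$, where $C(0)=C_0$ and
\begin{equation}\label{ode}
i\dot C=\mu\,\partial_{\bar C}\mathcal K,\qquad\mathcal K(t,C)=\tfrac2q\big(\tau|c_{11}|^q+\tau|c_{21}|^q+\E|W(t)+G^TCG'|^q\big).
\end{equation}
By Lemma \ref{lem:bg}, the vector field is locally Lipschitz in $C$ and continuous in $W$. The function $\mathcal K$ is unchanged if a row or column of $C$ is multiplied by a unimodular number. So the norm of each row and column is conserved.

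\begin{proposition}\label{prop:red}
Suppose $\|C_0\|\leq1$ and $\|v_0\|_2+\|Z\|_{L^\infty_tL^2}\leq A$. Then
\begin{equation}\label{holder}
\|U(t)-U(t')\|_2\lesssim_A(\tau|t-t'|)^{1/2}.
\end{equation}
For fixed $A,\tau,\sigma$ and $r<q$, uniformly as $n\to\infty$,
\[
\|h(t)-h^{C(t)}\|_2\leq o(1)t^{1/2},\quad\vp_{h(t)}=\vp_{C(t)}+o(1)\jp\rho,\quad\|h(t)\|_r\lesssim_d\|C_0\|+o(1).
\]
\end{proposition}

The proof rests on two lemmas.

\begin{lemma}\label{lem:mom}
If $h$ is symmetric, then $\|h\|_q\lesssim\tau^{1/q}\|h\|_2+n^{-2}\|h\|_{\cH^1}$.
\end{lemma}

\begin{proof}
It suffices to treat one pair $(\alpha,\beta)$. Write $u=e^{is\Delta}f_{\alpha\beta}$. Apply Khintchine's inequality in the row phases and then in the column phases. Next, conditionally on $s$, apply twice Rosenthal's inequality \cite{Ro} for nonnegative i.i.d.\ variables,
\[
\E\Big(\frac1m\sum_{i\leq m}Y_i\Big)^{q/2}\lesssim(\E Y_1)^{q/2}+m^{-p/2}\E Y_1^{q/2}.
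\]
This gives
\[
\|h\|_q^q\lesssim\|f_{\alpha\beta}\|_2^q+m^{-\frac2d}\|u\|^q_{L^q_{s,y}L^2_{y'}}+m^{-\frac{2(d-1)}d}\|u\|^q_{L^q_{s,y'}L^2_y}+m^{-2}\|u\|_q^q.
\]
Frequencies above $n^{d+2}$ are handled by \eqref{sob}. For the rest, interpolate Theorem \ref{thm:str} in dimensions $1$, $d-1$ and $d$ with the $L^2$ identity, and use Minkowski's inequality. The last three terms are then $O\big((m^{-2}\log n)^{\ell/d}\|f_{\alpha\beta}\|_2^q\big)$ with $\ell=1,d-1,d$. Finally, $m^{-2}\log n\lesssim\tau$.
\end{proof}

\begin{lemma}\label{lem:res}
Let $\|C\|\leq1$, and let $w$ be symmetric with $\|w\|_2\lesssim1$ and $\|w\|_{\cH^1}\lesssim n$. Then, uniformly as $n\to\infty$,
\[
\jp{F_W(h^C),w}=\jp{h^{\partial_{\bar C}\mathcal K},w}+o(1).
\]
\end{lemma}

\begin{proof}
Fix $\nu\in I_\alpha$ and $\nu'\in I'_\beta$. Put
\[
z=m^{-1/2}\vartheta(s,y_\nu),\quad z'=m'^{-1/2}\vartheta'_\beta(s,y'_{\nu'}),\quad\mathcal J(X,X')=\partial_{X_\alpha}\partial_{X'_\beta}F_W(X^TCX'),
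\]
where $\partial$ is the holomorphic Wirtinger derivative. If $\omega$ is uniform on the unit disc, Green's formula gives $\int_\T g(ze^{i\phi})e^{-i\phi}d\phi=z\,\E(\partial g)(z\omega)$. Apply this in $\phi_\nu$ and in $\phi'_{\nu'}$. If $w$ has profiles $w_{\alpha\beta}$ as in \eqref{sym}, we get the identity
\begin{equation}\label{pair}
\jp{F_W(h^C),w}=\sum_{\alpha,\beta}\int_{\T^{1+d}}Q_{\alpha\beta}\,\Theta_\beta\,\overline{e^{is\Delta}w_{\alpha\beta}},
\end{equation}
where $Q_{\alpha\beta}=\E[\mathcal J(\hat X,\hat X')\mid s,y_\nu,y'_{\nu'}]$. Here $\hat X,\hat X'$ are obtained from $X,X'$ by replacing $e^{i\phi_\nu},e^{i\phi'_{\nu'}}$ with independent uniform points $\omega,\omega'$ of the disc.

With $Y=X^TCX'$, direct differentiation gives
\[
\mathcal J=c_{\alpha\beta}\big(\partial F_W(Y)+Y\partial^2F_W(Y)\big)\pm(\det C)X_{3-\alpha}X'_{3-\beta}\,\partial^2F_W(Y).
\]
The function $F_S$ is $C^3$, and its second and third derivatives are $O(\jp Y^{p-1})$. Also $\partial F_S+Y\partial^2F_S=\frac{q^2}4|Y|^p+O(\jp Y^{p-1})$. Average over $W-S$, which is bounded in $L^2$. The first three derivatives of $F_W$ are then locally bounded, uniformly in $W$, and \eqref{elem} gives
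\begin{equation}\label{Jbound}
\mathcal J=\tfrac{q^2}4c_{\alpha\beta}|Y|^p+O\big(\jp Y^{p-p_1}\jp{X_{3-\alpha}X'_{3-\beta}}\big).
\end{equation}

Given $(s,y_\nu,y'_{\nu'})$, the four components of $\hat X,\hat X'$ are independent. The difference $\hat X^TC\hat X'-c_{\alpha\beta}zz'\omega\omega'$ has conditional $L^2$ norm $O(\jp z+\jp{z'})$. Also $\E|\omega|^p=2/q$ and $|zz'|^p=m^{-2}|\Theta_\beta|^p$. By \eqref{elem}, \eqref{Jbound} and $p_1\geq1/d$,
\begin{equation}\label{Qbound}
\begin{gathered}
Q_{\alpha\beta}=1_{\beta=1}\,m^{-2}F(c_{\alpha1})|\Theta|^p+e_{\alpha\beta},\\
|e_{\alpha\beta}|\lesssim1+|z|^p+|z'|^p+|zz'|^p\big(|z|^{-1/d}+|z'|^{-1/d}\big).
\end{gathered}
\end{equation}
For $\beta=2$ we have used $|z'|\leq1$ to absorb the main term into the error. By \eqref{theta1}, the main term for $\beta=1$ contributes $\tau F(c_{\alpha1})\jp{\Theta(0),w_{\alpha1}}+o(1)$ to \eqref{pair}.

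On a set $\{\Lambda(s)\leq K\}$ we have $z,z'\to0$, and the central limit theorem applies uniformly to the conditional law of $(\hat X,\hat X')$. The functions $\mathcal J$ are locally equicontinuous. They are uniformly integrable there, by \eqref{Jbound} and $p\leq\frac43$. The complement of this set has measure $O(K^{-4})$. Hence $e_{\alpha\beta}-\E\mathcal J(G,G')\to0$ in measure. Gaussian integration by parts gives
\[
\E\mathcal J(G,G')=\E\big[F_W(G^TCG')\bar G_\alpha\bar G'_\beta\big]=\tfrac2q\,\partial_{\bar c_{\alpha\beta}}\E|W+G^TCG'|^q.
\]

It remains to show that $\mathcal R=(e_{\alpha\beta}-\E\mathcal J(G,G'))\Theta_\beta$ contributes $o(1)$. By \eqref{Qbound}, we can write $\mathcal R=\mathcal R_1+\mathcal R_2$ with $|\mathcal R_1|\leq|\mathcal R|$ and
\begin{align*}
|\mathcal R_1|&\lesssim(1+|\vartheta|^p)|\Theta_\beta|,\\
|\mathcal R_2|&\lesssim m^{-4/3}\Big(|\vartheta||\vartheta'_\beta|^{1+p}+|\Theta_\beta|^{1+p}\big(|\vartheta|^{-1/d}+|\vartheta'_\beta|^{-1/d}\big)\Big).
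\end{align*}
By \eqref{theta2}, $\mathcal R_1$ is bounded in $L^r$ for some $r>2$. It tends to zero in measure, and hence in $L^2$. By \eqref{theta2} again, $\|\mathcal R_2\|_{q'}\lesssim m^{-4/3}$. This suffices, since Theorem \ref{thm:str} and \eqref{sob} give $\|e^{is\Delta}w_{\alpha\beta}\|_q\lesssim(\log n)^{1/q}\lesssim_\tau m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Lemmas \ref{lem:wp} and \ref{lem:mom} give $\|h\|_{\cH^1}\lesssim n$ and $\|h\|_q^q\lesssim\tau$. By conservation of mass,
\[
\|h(t)-h(t')\|_2^2\leq2|t-t'|\,\|F_W(h)\|_{L^\infty_tL^{q'}}\|h(t')\|_q\lesssim_A\tau|t-t'|.
\]
As $|\dot\sigma_\nu|\lesssim_A1$, this proves \eqref{holder}. For $w=h-h^{C(t)}$, the two lemmas and \eqref{bg1} give
\[
\tfrac d{dt}\|w\|_2^2\lesssim(1+\|h\|_q^p+\|h^C\|_q^p)\|w\|_q^2+o(1)\lesssim\tau\|w\|_2^2+o(1).
\]
Hence $\|w(t)\|_2^2\leq o(1)t$. By the central limit theorem, used as above, the bounded-Lipschitz distance between the laws of $h(t)$ and $G^TC(t)G'$ tends to zero. Together with the $L^q$ bound, this gives the last two claims.
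\end{proof}

We use \eqref{ode} on the invariant family of matrices satisfying
\begin{equation}\label{family}
|c_{11}|^2=|c_{22}|^2=a^2(1+\zeta),\qquad|c_{12}|^2=|c_{21}|^2=a^2(1-\zeta),
\end{equation}
where $a>0$ is fixed. For $|\zeta|<1$, put $\theta=-\mu\arg(c_{11}c_{22}\bar c_{12}\bar c_{21})$. The pair $(\theta,\zeta)$ determines $C$ up to the phases of its rows and columns. We have $\|C\|=2a$ and
\[
|\det C|^2=2a^4k,\qquad k=1-\cos\theta+\zeta^2(1+\cos\theta)\geq0.
\]
In polar coordinates, \eqref{ode} gives $a^2\dot\theta=\partial_\zeta\mathcal K$ and $a^2\dot\zeta=-\partial_\theta\mathcal K$. By \eqref{moment} and \eqref{phiC}, these equations read
\begin{equation}\label{pend}
\begin{aligned}
\dot\theta&=\tau a^p\big[(1+\zeta)^{p/2}-(1-\zeta)^{p/2}\big]-2a^2g\,\zeta(1+\cos\theta),\\
\dot\zeta&=a^2g\,(1-\zeta^2)\sin\theta,
\end{aligned}
\end{equation}
where
\begin{equation}\label{grav}
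g(t)=c_0\int_0^\infty\rho^{3-q}\vp_{W(t)}\vp_{C(t)}^2\,d\rho,\qquad c_0=4c_q/q.
\end{equation}
For small $\zeta$ this is a pendulum with gravity $g$, and $\theta=0$ is its upright position. The rest of the solution acts on it only through $g$.

\subsection{Controlling the interaction between levels}\label{sec:levels}

Let $f,\varepsilon$ be as in Proposition \ref{prop:main}. We may assume that $\varepsilon<\min(1,\varepsilon_0/2)$. Fix $0<\sigma\ll\varepsilon$. We first choose a smooth $f_0$ with $\|f_0-f\|_2<\varepsilon/2$ such that, with $\Phi_*=\vp_{f_0}\vp_{S_\sigma}$,
\[
g_*:=c_0\int_0^\infty\rho^{3-q}\Phi_*\,d\rho>0,\qquad B_*:=2c_0\int_0^\infty\rho^{7-q}\Phi_*\,d\rho\neq0.
\]
The first condition always holds, since the Fourier transform of the planar Riesz kernel shows that $g_*$ is a positive multiple of $\E|f_0+S_\sigma|^{q-4}$. For the second, note that $B_*=\int_{\T^d}D(f_0(x))dx$, where $D$ is bounded and Lipschitz, $D(0)>0$, and $D$ vanishes at infinity. Pick $z_1$ with $D(z_1)\neq D(0)$. On a set of small measure, replace $f$ either by $0$ or by $z_1$. One of the two choices gives a nonzero integral, and we mollify it.

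From now on constants may depend on $f_0$ and $\sigma$. Let $\gamma_1$ be large, and put
\[
\gamma_{j+1}=\gamma_j^{41/40},\qquad a_j=\gamma_j^{-1/1600},\qquad\tau_j=\frac{\gamma_j^2}{p\,g_*a_j^q},\qquad T_j=\frac{\log\gamma_j}{\gamma_j}.
\]
Put $\sigma_1=\sigma$, and $\sigma_j=a_j$ for $j\geq2$. Fix exponents $2\leq r_j<q$ increasing to $q$. We write $o(1)$ for quantities that tend to zero as $\gamma_1\to\infty$, uniformly in all other choices.

Level $j$ uses the construction of Section \ref{sec:pend} with parameters $\tau_j,\sigma_j,n_j$, and the substitution $R^j$ with parameter $\lambda_j$. The integers $n_j,\lambda_j$ are chosen below. A \emph{configuration of depth $M$} is a list of matrices $C_1(0),\dots,C_M(0)$ of the form \eqref{family}, with $a=a_j$ and $|\zeta_j(0)|\leq\frac14$. It determines the data
\[
U_j(0)=h^{C_j(0)}+S_{\sigma_j},\qquad f_j=f_0+\sum_{i=1}^jR^i_0U_i(0).
\]

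Let $u_M$ solve \eqref{NLS} with the smooth datum $f_M$, and put $Z_M=0$. For $j=M,\dots,1$, let $(u_{j-1},U_j)$ solve \eqref{sys} with background $Z_j$ and data $(f_{j-1},U_j(0))$, and put $Z_{j-1}=Z_j+U_j$. Then each $u_j$ solves \eqref{NLSZ} with background $Z_j$ and datum $f_j$. We write $h_j,C_j,\theta_j,\zeta_j,k_j,g_j$ for the objects of Section \ref{sec:pend}. Put
\[
\Phi_j=\vp_{u_{j-1}(t)}\vp_{S_{\sigma_j}},\qquad\psi_j=\vp_{h_j(t)^{[t]}},\qquad\|\Phi\|_{(\ell)}=\int_0^\infty\rho^{3-q}\jp\rho^\ell|\Phi|\,d\rho,
\]
and note that $\|\vp_{S_{\sigma_j}}\|_{(6)}<\infty$. Define $e_j$ by
\begin{equation}\label{rec}
\Phi_{j+1}=\Phi_j\,\psi_j\,\vp_{S_{\sigma_{j+1}}}+e_j.
\end{equation}
For a second configuration of the same depth we use tildes, and we write $\delta Y=\tilde Y-Y$.

\begin{lemma}\label{lem:choice}
One can choose $n_1,\lambda_1,n_2,\lambda_2,\dots$ in this order so that, for all $M\geq j$ and all configurations of depth $M$,
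\begin{gather}
\|h_j-h^{C_j}\|_2\leq\gamma_j^{-1}t^{1/2},\qquad|\vp_{h_j}-\vp_{C_j}|\leq\gamma_j^{-1}\jp\rho,\label{A1}\\
\|u_j-u_{j-1}\|_{L^\infty_tL^2_x\cap L^{r_j}_{t,x}}\lesssim_d\sigma_j,\qquad\|\delta u_j\|_2\geq\|\delta U_j\|_2-\gamma_j^{-1},\label{A2}\\
\|e_j\|_{(5)}\leq a_j.\label{A3}
\end{gather}
If the two configurations agree at levels $1,\dots,j$, then also
\begin{equation}\label{A4}
\|\delta e_j\|_{(0)}\leq a_jt^{1/16}.
\end{equation}
\end{lemma}

\begin{proof}
If each $\lambda_j$ is large, Lemma \ref{lem:equi} gives $\|f_j-f_0\|_2\lesssim_d\sigma$. So Proposition \ref{prop:red} applies at every level with one value of $A$. Choose $n_j$ so that \eqref{A1} holds and $\|h_j\|_{r_j}\lesssim_da_j$.

Put $\kappa=10^{-4}$. For $l\geq2$, \eqref{holder} and $1\leq\tau_l\leq\gamma_l^3$ give
\[
\|U_l(t)-U_l(t')\|_2\lesssim\min\big(a_l,(\tau_l|t-t'|)^{1/2}\big)\leq a_l^{1/2}|t-t'|^\kappa.
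\]
Hence $\|Z_j\|_{C^\kappa_tL^2}\leq1$ for $j\geq1$, whatever the later choices are. Thus Proposition \ref{prop:avg} and Lemma \ref{lem:equi} apply uniformly as $\lambda_j\to\infty$. They give \eqref{A2} and show that $\|e_j\|_{(5)}\to0$.

If the configurations agree up to level $j$, then \eqref{avg2} and Lemma \ref{lem:wp} give
\[
\|\delta u_j\|_2+\|\delta u_{j-1}\|_2+\|\delta h_j\|_2\leq K_jt^{1/8},
\]
with $K_j$ independent of $\lambda_j$. So $\|\delta e_j\|_{(0)}\leq K_j't^{1/8}$, with $K_j'$ independent of $\lambda_j$. Take the geometric mean of this bound and the uniform smallness of $e_j$. This gives \eqref{A4} for large $\lambda_j$.
\end{proof}

The factor $t^{1/16}$ in \eqref{A4} is important. The error at a fixed level is far larger than the signals exchanged by very high levels. However, those levels act on short time intervals, during which this error is almost the same in both solutions.

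\begin{proposition}\label{prop:int}
On $[0,T_1]$ we have $|\zeta_j|\leq\frac12$ and $g_j=g_*+o(1)$. Suppose two configurations of depth $M$ differ only at level $M$. Then for $j<M$ and $t\leq T_j$,
\begin{equation}\label{dg}
\delta g_j=-\sum_{l=j+1}^MB_{jl}(t)\,a_l^4\,\delta k_l+O\big(a_j^4|\delta k_j|+\gamma_j^{-1/25}\big),
\end{equation}
where $B_{jl}=B_*+o(1)$.
\end{proposition}

\begin{proof}
By \eqref{rec} and \eqref{A3}, $\|\Phi_j\|_{(5)}\leq\|\vp_{S_\sigma}\|_{(5)}+\sum a_i\lesssim1$. Since $\psi_j\vp_{S_{\sigma_{j+1}}}=1+O(a_j\rho)$, it follows that $\|\Phi_{j+1}-\Phi_j\|_{(4)}\lesssim a_j$. Lemma \ref{lem:wp} gives $\|u_0(t)-f_0\|_2\lesssim t^{1/2}$. Therefore
\begin{equation}\label{Phi}
\|\Phi_j\|_{(5)}\lesssim1,\qquad\|\Phi_j-\Phi_*\|_{(4)}=o(1)\qquad\text{on }[0,T_1].
\end{equation}
By \eqref{grav} and independence,
\begin{equation}\label{gj}
g_j=c_0\int_0^\infty\rho^{3-q}\,\Phi_j\,\vp_{C_j}^2\prod_{l=j+1}^M\vp_{h_l}\vp_{S_{\sigma_l}}\,d\rho.
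\end{equation}
Each factor after $\Phi_j$ has modulus at most $1$, and equals $1+O(a_l\rho)$ if it belongs to level $l$. So $g_j=g_*+o(1)$. By \eqref{pend}, $\dot\zeta_j=O(a_j^2)$, which gives $|\zeta_j|\leq\frac12$.

For $i<M$, the two pendula at level $i$ have the same initial state. By \eqref{pend}, $|\delta\zeta_i|\lesssim a_i^2t$, and then $|\delta\theta_i|\lesssim\gamma_i^2t^2+t$. The phases of the rows and columns of $C_i$ do not affect the law of $(h^{C_i})^{[t]}$. So \eqref{A1} gives
\[
|\delta\psi_i|\lesssim a_i\rho\,(\gamma_i^2t^2+t^{1/2}).
\]
By \eqref{rec}, \eqref{A4} and \eqref{Phi},
\[
\|\delta\Phi_{i+1}\|_{(0)}\leq\|\delta\Phi_i\|_{(0)}+O\big(a_i(\gamma_i^2t^2+t^{1/16})\big).
\]
Also $\|\delta\Phi_1\|_{(0)}\lesssim t^{1/2}$. Summing over $i<j$, we obtain for $t\leq T_j$
\[
\|\delta\Phi_j\|_{(0)}\lesssim\gamma_j^{-2/41}(\log\gamma_j)^2+T_j^{1/16}\lesssim\gamma_j^{-1/25}.
\]

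By \eqref{A1}, replacing each $\vp_{h_l}$ in \eqref{gj} by $\vp_{C_l}$ costs $O(\gamma_j^{-1})$. Now take the difference of the two products one factor at a time. By \eqref{phiC},
\[
\delta\vp_{C_l}=-2a_l^4\rho^4\,\vp_{C_l}\vp_{\tilde C_l}\,\delta k_l.
\]
This gives \eqref{dg} with $B_{jl}=2c_0\int\rho^{7-q}\Phi_j\,(1+O(a_j\rho))\,d\rho$. By \eqref{Phi}, this equals $B_*+o(1)$.
\end{proof}

\subsection{Propagating the instability}

Put $\eta_j=\gamma_j\zeta_j/(a_j^2g_*)$. At level $j$ we use the time variable $s=\gamma_jt$, and a prime denotes $d/ds$. As long as $|\eta_j|\leq1$, the system \eqref{pend} reads
\begin{equation}\label{scaled}
\theta_j'=\big(1+O(\gamma_j^{-2})\big)\eta_j,\qquad\eta_j'=\big(1+O(\gamma_j^{-2})\big)\frac{g_j}{g_*}\sin\theta_j.
\end{equation}
Let $0<\chi<10^{-4}$ be an absolute constant. It is fixed in the proof of Lemma \ref{lem:fall}, and $\gamma_1$ is taken large afterwards.

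\begin{lemma}\label{lem:tune}
For every $M$ there is a configuration of depth $M$ such that, for all $j\leq M$ and $t\leq T_1$,
\begin{equation}\label{tuned}
\chi e^{-3\gamma_jt}\leq\theta_j\leq\chi e^{-\gamma_jt/3},\qquad|\eta_j|\leq2\theta_j,\qquad k_j\leq\chi^2e^{-2\gamma_jt/3}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in[\frac12,2]^M$, take $\theta_j(0)=\chi$ and $\eta_j(0)=-x_j\chi$, with the entries of $C_j(0)$ other than $c_{11}$ positive. By Lemma \ref{lem:wp}, all the pendula depend continuously on $x$.

Put $\varsigma_j=-\eta_j/\theta_j$. While $\frac13\leq\varsigma_j\leq3$, \eqref{scaled} and Proposition \ref{prop:int} give
\[
\theta_j'=-(1+o(1))\varsigma_j\theta_j,\qquad|\varsigma_j'-(\varsigma_j^2-1)|\leq\tfrac1{10}.
\]
So $\varsigma_j$ crosses each endpoint of $[\frac12,2]$ transversally and outwards. Let $\Psi_j(x)$ be its value when it first meets an endpoint, or its value at $t=T_1$ if it has not done so by then. By transversality, $\Psi_j$ is continuous. It equals $x_j$ on the faces $x_j=\frac12$ and $x_j=2$.

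The Poincar\'e--Miranda theorem gives a point where $\Psi_j=1$ for every $j$. There $\frac12<\varsigma_j<2$ throughout $[0,T_1]$, and \eqref{tuned} follows.
\end{proof}

Fix this configuration. The second configuration is the same, except that $\tilde\theta_M(0)=\pi$ and $\tilde\zeta_M(0)=0$. This is an equilibrium of \eqref{pend}, so $\tilde k_M\equiv2$.

\begin{lemma}\label{lem:fall}
There is an absolute constant $c_*>0$ such that
\begin{equation}\label{fall}
\gamma_j\int_0^{T_j}\tilde k_j\,dt\geq c_*\qquad\text{for all }j\leq M.
\end{equation}
Moreover, for each $j<M$ there is $t\leq T_j$ with $\|\delta C_j(t)\|\gtrsim a_j$.
\end{lemma}

\begin{proof}
We use downward induction. The case $j=M$ is clear. Suppose \eqref{fall} holds at level $j+1$. Write $\gamma=\gamma_j$ and $L=\log\gamma$, and drop the index $j$ from $\theta$ and $\eta$.

We claim that $(\tilde\theta,\tilde\eta)$ leaves the square $[-\frac1{10},\frac1{10}]^2$ at some time $s\leq L$. Suppose not. Then $|\delta k_j|\lesssim|\delta\theta|+\gamma^{-2}$. By \eqref{scaled} and \eqref{dg}, on $[0,L]$ we have
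\[
\delta\theta'=\delta\eta+O(\gamma^{-2}),\qquad\delta\eta'=b(s)\,\delta\theta-\frac{B_*}{g_*}P\sin\theta+O(\gamma^{-1/25}),
\]
where $\frac12\leq b\leq2$ and $P=\sum_{l>j}(B_{jl}/B_*)a_l^4(\tilde k_l-k_l)$.

Solve $\omega'=\omega^2-b$ backwards from $\omega(L)=1$. Then $\frac12\leq\omega\leq2$. The function $\Xi=\delta\eta+\omega\,\delta\theta$ vanishes at $0$ and satisfies
\[
\Xi'=\omega\Xi-\frac{B_*}{g_*}P\sin\theta+O(\gamma^{-1/25}).
\]
Therefore
\begin{equation}\label{Xi}
e^{-\int_0^L\omega}\,\Xi(L)=-\frac{B_*}{g_*}\int_0^Le^{-\int_0^s\omega}P\sin\theta\,ds+O(\gamma^{-1/25}).
\end{equation}
All the $k_l$ and $\tilde k_l$ are nonnegative, so
\[
P\geq\tfrac12a_{j+1}^4\tilde k_{j+1}-2\sum_{l>j}a_l^4k_l.
\]
Thus we need no information about the higher pendula after they have fallen.

Put $\Sigma=a_{j+1}^4\gamma_j/\gamma_{j+1}$, and note that $\Sigma\geq\gamma^{-1/30}$. Since $\gamma_jT_{j+1}\leq1$, the induction hypothesis gives $\int_0^1a_{j+1}^4\tilde k_{j+1}\,ds\geq c_*\Sigma$. By \eqref{tuned}, with absolute constants,
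\[
0<\sin\theta\leq\chi,\qquad\sin\theta\gtrsim\chi\ \text{ on }[0,1],\qquad\sum_{l>j}a_l^4\int_0^Lk_l\,ds\lesssim\chi^2\Sigma.
\]
So the integral in \eqref{Xi} is at least $(c\,c_*\chi-C\chi^3)\Sigma$, with $c,C>0$ absolute. Fix $\chi$ so that the bracket is positive. For large $\gamma_1$ we obtain $|\Xi(L)|\gtrsim\gamma^{1/2-1/30}$. This is impossible inside the square, and the claim follows.

Let $s_*$ be the first time at which $(\tilde\theta,\tilde\eta)$ reaches the boundary. In the square, $|\tilde\theta'|$ and $|\tilde\eta'|$ are at most $\frac15$. So $s_*\geq\frac14$, and one of $|\tilde\theta|,|\tilde\eta|$ is at least $\frac1{20}$ throughout $[s_*-\frac14,s_*]$. In the second case $|\tilde\theta'|\geq\frac1{40}$ there. In both cases, $\frac1{640}\leq|\tilde\theta|\leq\frac1{10}$ on a set of measure at least $\frac18$.

This gives \eqref{fall} with $c_*=\frac18(1-\cos\frac1{640})$, which does not depend on $\chi$. Since $0<\theta<10^{-4}$, on the same set we have $\|\delta C_j\|\gtrsim a_j$.
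\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $u^M$ and $\tilde u^M$ be the solutions $u_M$ and $\tilde u_M$ for the two configurations of depth $M$. By \eqref{A2}, $\|u^M(0)-f_0\|_2\lesssim_d\sigma$ and $\|u^M(0)-\tilde u^M(0)\|_2\lesssim\sigma_M$. This gives (1).

For fixed $j$, the functions $u_j$ arising from all configurations are bounded in $L^\infty_tH^1\cap\mathrm{Lip}_tH^{-1}$. So they form a precompact subset of $C_tL^q_x$. If $r\leq r_j$ and $M\geq j$, then \eqref{A2} gives
\[
\|u_M-u_j\|_{L^\infty_tL^2_x\cap L^r_{t,x}}\lesssim a_{j+1}.
\]
This gives (2).

Finally, at the time provided by Lemma \ref{lem:fall}, \eqref{A1} and \eqref{A2} give
\[
\|\delta u_M\|_2\geq\|\delta u_j\|_2-O(a_{j+1})\geq\|\delta C_j\|-3\gamma_j^{-1}-O(a_{j+1})\gtrsim a_j.
\]
This is (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rect}}

On any rectangular torus, the case $\lambda=1$ of Lemma \ref{lem:weight} holds by \cite{BD}. Hence Lemma \ref{lem:wp} holds with $\Delta_{\mathbf b}$ in the equation for $v$, with $\varepsilon_0$ and the a priori bounds locally uniform in $\mathbf b$. We leave the spaces $\cH^\sigma$ unchanged, so Section \ref{sec:pend} is unaffected.

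Suppose $\mathbf b$ is rational. Choose a positive integer $D$ with every $D/b_i\in\Z$, and replace $(t,x_i)$ in \eqref{subst} by $(D^2t,Dx_i/b_i)$. Then $R$ produces free waves for $\Delta_{\mathbf b}$. Lemma \ref{lem:weight} holds for the resulting weights, using cosets of $\prod_i(\lambda D/b_i)\Z$. In Step 1 of Proposition \ref{prop:avg}, $k_i$ is replaced by $b_ik_i/D$, and the polynomial has rational coefficients with a fixed denominator. The remaining arguments are unchanged.

For the residual set, we first note that, once $R$ is fixed, solutions depend continuously on $\mathbf b$ in $C_tL^q_x$. This continuity is uniform over the data and backgrounds of Proposition \ref{prop:avg}. Indeed, apply the difference estimate of Lemma \ref{lem:wp} after projecting to frequencies at most $N$. The additional errors are $O(N|\mathbf b-\mathbf b'|+N^{-2/(d+2)})$, and we then interpolate with the $H^1$ bound.

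Consequently, suppose level $j$ is constructed at a rational $\mathbf b$, with $\lambda_j$ large. On a neighbourhood of $\mathbf b$, the error in \eqref{avg1} remains as small as required, and the proof of \eqref{avg2} gives at most twice the original constant. So the conclusions of Lemma \ref{lem:choice} at level $j$ hold throughout that neighbourhood.

Now fix $f$, $\varepsilon$, and an open ball $\mathcal O$ with compact closure in $(0,\infty)^d$. Play the Banach--Mazur game in $\mathcal O$. At our $j$-th move, we pick a rational point in the open set offered, construct level $j$ there, and reply with such a neighbourhood. At every point of the intersection, Lemma \ref{lem:choice} holds for all $j$, and therefore so does Proposition \ref{prop:main}. By the Banach--Mazur theorem \cite{Ox}, that proposition holds for a residual set of $\mathbf b\in\mathcal O$. It remains to intersect over a countable dense set of $f$ and a sequence $\varepsilon\to0$, and to cover $(0,\infty)^d$ by countably many balls. \qed

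\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. \textbf{3} (1993).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001).

\bibitem{CQ} M. Christ and R. Quilodr\'an, \emph{Gaussians rarely extremize adjoint Fourier restriction inequalities for paraboloids}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{CP} M. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

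\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010).

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{HK1} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, arXiv:2309.14275.

\bibitem{HK2} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2502.17073.

\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. \textbf{159} (2011).

\bibitem{KV} R. Killip and M. Vi\c san, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. \textbf{23} (2016).

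\bibitem{Ki} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{KK} B. Kwak and S. Kwon, \emph{Critical local well-posedness of the nonlinear Schr\"odinger equation on the torus}, arXiv:2411.17147.

\bibitem{Lee} G. E. Lee, \emph{Local wellposedness for the critical nonlinear Schr\"odinger equation on $\T^3$}, arXiv:1805.08944.

\bibitem{Lo} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969).

\bibitem{Mo} L. Molinet, \emph{On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation}, arXiv:0806.4538.

\bibitem{Ox} J. C. Oxtoby, \emph{The Banach--Mazur game and Banach category theorem}, Contributions to the Theory of Games III, Princeton University Press, 1957.

\bibitem{Ro} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. \textbf{8} (1970).

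\bibitem{Tao} T. Tao, \emph{A pseudoconformal compactification of the nonlinear Schr\"odinger equation and applications}, New York J. Math. \textbf{15} (2009).

\bibitem{Wei} L. Wei, \emph{Sharp endpoint Strichartz estimates on the torus from a single subcritical estimate}, arXiv:2612.43362.

\end{thebibliography}

\end{document}
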